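\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\AI}{A_\infty}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\E}{\epsilon}
\newcommand{\HH}[1]{\widehat{#1}}
\newcommand{\WT}[1]{\widetilde{#1}}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Aff}{Aff}

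\begin{document}
\title{On the periods of family Floer mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Family Floer theory builds a rigid analytic mirror from a Lagrangian torus
fibration, by gluing torus charts with maps which count holomorphic discs of
Maslov index zero. A mirror built from disc counts is expected to be written in
canonical coordinates. This is known for toric Calabi-Yau manifolds, where it is
deduced from toric mirror theorems.

We prove it for every fibration with unobstructed fibers of Maslov class zero.
The mirror has a volume form whose periods over tropical one-cycles are the
exponentiated symplectic areas, and it has an atlas whose wall-crossing maps
satisfy the normalization condition of Gross and Siebert. The proof evaluates a
new cochain of the cyclic bar complex on the cycle given by a bounding cochain.
\end{abstract}
\maketitle

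\section{Introduction}
According to Strominger, Yau and Zaslow \cite{SYZ}, the mirror of a Calabi-Yau
manifold is a moduli space of Lagrangian tori with flat line bundles. Fukaya
\cite{Fu1} proposed to construct it from the $\AI$-algebras of Fukaya, Oh, Ohta
and Ono \cite{FOOO}, and this was carried out by Tu \cite{Tu} and Yuan \cite{Y1}.
The input is a smooth Lagrangian torus fibration $X_0\to B$ on an open subset of
a symplectic manifold $X$, typically the regular part of a singular fibration.
The output is a rigid analytic space $Y\to B$ over the Novikov field $\Lambda$,
called the family Floer mirror. Its charts are domains in an algebraic torus.
They are glued by wall-crossing maps, which count discs in the whole of $X$.

Classical mirror symmetry matches the parameters of the two sides by the mirror
map, which is defined through periods of a volume form. Gross and Siebert
\cite[Conjecture 0.2, Remark 5.1]{GS} conjectured that a mirror built from disc
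counts is already written in canonical coordinates, so that its exponentiated
periods are the K\"ahler parameters. Their algebraic construction imposes a
\emph{normalization condition} for this purpose: the logarithm of a wall-crossing
factor has no constant term. For the spaces obtained from that construction the
period formula was proved by Ruddat and Siebert \cite{RS}.

For holomorphic discs nothing can be imposed, and the conjecture becomes an
infinite system of identities among open Gromov-Witten invariants. Chan, Lau and
Leung \cite{CLL} formulated it for toric Calabi-Yau manifolds. That case was
proved in \cite{CLT}, \cite{CCLT} (see also \cite{La}), by converting open
invariants to closed ones and applying toric mirror theorems. The mirror map can
also be recovered from homological mirror symmetry when the latter is known
\cite{GPS}. Neither method applies to a general fibration.

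We prove the conjecture for family Floer mirrors. Throughout, $(X,\omega)$ is
closed or convex at infinity, of dimension $2n\geq 4$. The base $B$ is connected,
and the fibers $L_q$ carry orientations and spin structures which vary
continuously. Unobstructed means that the obstruction ideal of \cite{Y1} is zero,
so that $Y$ is an affinoid torus fibration over $B$ (see section 6).

Let $\underline N$ be the local system $q\mapsto H_1(L_q;\ZZ)$. A \emph{tropical
one-cycle} $\sigma\in H_1(B;\underline N)$ is a graph in $B$ with a loop in the
fiber over each edge. These loops sweep out a surface in $X$, whose area we denote
by $\omega(\sigma)$. On the mirror side, a volume form $\Omega$ on $Y$ has a period
$\Per_\Omega(\sigma)\in\Lambda^\times$ in the sense of Kontsevich and Soibelman
\cite[\S 7]{KS}. This is the non-archimedean form of the canonical coordinate
$\exp\big((2\pi i)^{1-n}\int\Omega\big)$, and we recall it in section 6.

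\begin{theorem}\label{thm:period}
Let $X_0\to B$ be a Lagrangian torus fibration whose fibers are unobstructed and
have Maslov class zero in $X$. Then its family Floer mirror $Y$ has a nowhere
vanishing analytic $n$-form $\Omega$, independent of all auxiliary choices, such
that
$$\Per_\Omega(\sigma)=T^{\omega(\sigma)}\qquad\text{for all }\sigma\in H_1(B;\underline N).$$
\end{theorem}

Nothing is assumed on $X\setminus X_0$. If the invertible functions on $Y$ are
constant, as one expects for compact Calabi-Yau manifolds, then every volume form
is a constant multiple of $\Omega$. The theorem follows from a statement on the
gluing maps.

\begin{theorem}\label{thm:atlas}
Under the same assumptions, $Y$ has an atlas in which each transition map is the
classical monomial change of coordinates, followed by a convergent product of maps
$$y^\gamma\mapsto y^\gamma\exp\big(\langle\xi,\gamma\rangle T^\lambda y^\delta\big),
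\qquad \delta\neq0,\quad\langle\xi,\delta\rangle=0 .$$
Here $\gamma,\delta\in H_1(L_q;\ZZ)$ and $\xi\in H^1(L_q;\CC)$.
\end{theorem}

Maps of this shape are familiar when a single disc class is responsible for the
wall \cite{A}, and for K3 surfaces \cite{Li}. In higher dimensions, discs whose
boundaries add up to zero also contribute, and the condition $\delta\neq 0$
constrains their counts. In general one has to change the usual charts to obtain
the above form. Between chambers without discs no change is needed.

\begin{theorem}\label{thm:wall}
Let $L\subset X$ be a Lagrangian torus of Maslov class zero. Let $J_0,J_1$ be
tame almost complex structures, for each of which $L$ bounds no non-constant
holomorphic disc and meets no non-constant holomorphic sphere. Then the
wall-crossing map $y^\gamma\mapsto y^\gamma f_\gamma(y)$ from $J_0$ to $J_1$
preserves $d\log y_1\wedge\cdots\wedge d\log y_n$, and each $\log f_\gamma$ has
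constant term zero.
\end{theorem}

The method can be phrased in the language of Cho's study \cite{C} of $\AI$-algebras with $\fm_0\neq 0$.
Their cyclic bar complex, with the words of length zero included, has a homology
which is invariant under homotopy equivalence, and a bounding cochain $b$ gives a
cycle $e^b$. Hence one can look for invariants of $b$ by evaluating cyclic
cochains on $e^b$. The operator $\fp$ of \cite[\S3.8]{FOOO} gives one such cochain
for each closed form on $X$, by evaluation at an interior point of the disc. We
construct cochains from closed forms on the \emph{torus} instead. When the
boundary of a disc closes up in the universal cover of $L$, it has a center of
mass, and we evaluate the form at that center. For $(n-1)$-forms this gives an
invariant $\kappa(b)\in H^1(L;\Lambda)$. Its derivative with respect to $b$ turns
out to be a volume form, and the charts of Theorem \ref{thm:atlas} are those in
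which this form is standard and $\kappa=0$.

For example, let $n=3$ and consider a single disc of least area with contractible
boundary. The corresponding term of $b$ is dual to a surface in $L$ which bounds
this loop, and the surface is determined only up to $H_2(L)$. The condition
$\kappa=0$ selects the surface which lifts to the universal cover.

We remark that $\kappa$ is modeled on the superpotentials of Fukaya \cite{Fu2} and
of Solomon and Tukachinsky \cite{ST}, which also need the term of length zero. The
use of the center is analogous to the passage from group cocycles to cyclic
cocycles in \cite{CM}. Like the construction of $Y$ itself, our proofs rest on the
Kuranishi structures and perturbations of \cite{Fu1}.

Section 2 sets up the wall-crossing group and its action on bounding cochains.
Section 3 derives the volume form and the normalized charts from one formula for
the derivative of $\kappa$. Section 4 lists the facts on moduli spaces that we
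use. In section 5 we construct $\kappa$ and prove that formula, and in section 6
we prove the three theorems.

\section{Algebraic setup}
\subsection{Coefficients}
Let $\Lambda$ be the field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\CC$ and
real $\lambda_i\to\infty$, and let $\Lambda_0$ be its valuation ring. We fix
$E>0$ until section 6. A \emph{coefficient ring} is a ring
$$A=(\Lambda_0/T^E\Lambda_0)[\E_1,\dots,\E_r]/(\E_1^2,\dots,\E_r^2),\qquad r\geq 0 .$$
The variables $\E_i$ are used only to differentiate. Every finitely generated
ideal in the maximal ideal $A_+$ is nilpotent, so the series below are finite sums.

Let $L$ be an oriented $n$-torus, $n\geq 2$. We put
$$N=H_1(L;\ZZ),\quad H=H^1(L;\CC),\quad \CO=A[N],\quad \CO_+=A_+[N].$$
The monomials of $\CO$ are written $y^\gamma$, and $\ct:\CO\to A$ is the
coefficient of $y^0$. Maps defined on $\CO$ are applied to $H\otimes\CO$ and
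$\Omega^*(L)\otimes\CO$ through the second factor.

Put $V=N\otimes\RR$ and $\TT=V/N$. We choose a smooth map $\sa:L\to\TT$ which
induces the identity of $N$, and orient $\TT$ so that $\sa$ has degree one. An
element of $H$ is regarded as a constant one-form on $\TT$, and by pull-back as a
closed one-form on $L$.

A submonoid $G\subset\RR_{\geq0}\times N$ is \emph{gapped} if it has finitely many
elements $(\lambda,\gamma)$ with $\lambda$ below any given bound, and only $(0,0)$
has $\lambda=0$. For $r=0$, an expression is \emph{supported on $G$} if it involves
only monomials $T^\lambda y^\gamma$ with $(\lambda,\gamma)\in G$. This notion will
control convergence. The inductive constructions of sections 2 and 3 use only
products and linear operations on the coefficients of monomials. Hence they give
output supported on $G$ from input supported on $G$.

\subsection{The wall-crossing group}
For $v\in H\otimes\CO$, let $\partial_v$ be the derivation
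$y^\gamma\mapsto\langle v,\gamma\rangle y^\gamma$. For $F\in H\otimes\CO_+$, let
$\phi_F$ be the $A$-algebra automorphism
$$\phi_F(y^\gamma)=y^\gamma\exp\langle F,\gamma\rangle .$$
These form a group $\CG$, with
\begin{equation}\label{eq:group}
\phi_F\,\phi_{F'}=\phi_{F+\phi_F(F')}.
\end{equation}
Taking the logarithm, each element of $\CG$ is $\exp\partial_v$ for a unique
$v\in H\otimes\CO_+$.

Let $\Omega_0=d\log y_1\wedge\cdots\wedge d\log y_n$ for an oriented basis of $N$.
The residue $\Res(f\Omega_0)=\ct f$ vanishes on exact forms, so it is invariant
under $\CG$. As the pairing $\ct(fg)$ is non-degenerate, $\phi_F$ preserves
$\Omega_0$ if and only if $\ct\circ\,\phi_F=\ct$.

\begin{definition}
We call $\phi_F$ \emph{normalized} if $\ct\circ\,\phi_F=\ct$ and $\ct F=0$. We call
it \emph{elementary} if $F=ay^\delta\xi$ with $a\in A_+$, $\xi\in H$,
$\delta\neq0$ and $\langle\xi,\delta\rangle=0$.
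\end{definition}

\begin{lemma}\label{lem:elem}
The normalized elements form the subgroup of $\CG$ generated by the elementary
ones.
\end{lemma}
\begin{proof}
They form a subgroup by \eqref{eq:group}. For an elementary element we have
$\phi_F=\exp\partial_F$ and $\ct\circ\,\partial_F=0$, so it is normalized.

Conversely, let $\phi_F$ be normalized, $F=\sum F_\delta y^\delta$. Suppose that
$F$ has coefficients in $I^j$, where $I\subset A_+$ is a nilpotent ideal and
$j\geq1$. We have $F_0=0$, and the equation $\ct\phi_F(y^{-\delta})=0$ for
$\delta\ne0$ gives $\langle F_\delta,\delta\rangle\in I^{j+1}$. So $\phi_F$ agrees
modulo $I^{j+1}$ with a product of elementary elements. Divide by this product and
repeat.
\end{proof}

\subsection{Bounding cochains and the cyclic bar complex}
Let $C=\Omega^*(L)\otimes\CO$. We consider $\AI$-structures
$\fm_k=\sum_\beta z^\beta\fm_{k,\beta}$ on $C$ which deform the de Rham algebra.
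Here $z^\beta=T^{\omega(\beta)}y^{\partial\beta}$, and $\beta$ runs over finitely
many classes, with $\omega(\beta)>0$ for $\beta\neq0$. For
$b\in\Omega^1(L)\otimes\CO_+$ we put $e^b=1+b+b\otimes b+\cdots$ and
$$\fm(e^b)=db+\sum_{\beta\neq0}z^\beta\fm_\beta(e^b),\qquad
\fm_\beta(e^b)=\sum_{k\geq0}\fm_{k,\beta}(b,\dots,b).$$
We assume the divisor identity: for closed $a\in\Omega^1(L)\otimes\CO_+$,
\begin{equation}\label{eq:divisor}
\fm_\beta(e^{b+a})=\exp\langle a,\partial\beta\rangle\,\fm_\beta(e^b).
\end{equation}

The element $b$ is a \emph{bounding cochain} if $\fm(e^b)=0$. Equivalently, $e^b$
is a cycle of the cyclic bar complex
$$B^{cyc}C=\bigoplus_{k\geq0}B^{cyc}_kC$$
of \cite{C}, where $B^{cyc}_kC$ consists of the cyclically invariant tensors of
length $k$ and $B_0^{cyc}C=A$. We take tensor products over $A$ and not over $\CO$,
since our cochain will depend on the power of $y$ in each factor.

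By \eqref{eq:divisor}, adding an exact form to a bounding cochain gives another one.

\begin{definition}
A \emph{chart} is a bounding cochain modulo $d\Omega^0(L)\otimes\CO_+$.
\end{definition}

A chart assigns a bounding cochain to each flat line bundle $y$, and so it gives
coordinates on the moduli space of such pairs. We define
$$\phi_F\cdot b=\phi_F(b)+F .$$
This is an action of $\CG$ by \eqref{eq:group}. It preserves bounding cochains,
because \eqref{eq:divisor} gives $\fm(e^{\phi_F\cdot b})=\phi_F(\fm(e^b))$.

\begin{lemma}\label{lem:torsor}
If a chart exists, then $\CG$ acts freely and transitively on the set of charts.
\end{lemma}
\begin{proof}
Choose a splitting $\Omega^1(L)=H\oplus d\Omega^0(L)\oplus K$, so that $d$ is
injective on $K$. Let $b,b'$ be bounding cochains. Let $I$ be a nilpotent ideal
containing their coefficients and all $T^{\omega(\beta)}$, $\beta\neq0$. If
$b'-b\equiv0$ modulo $I^j$, then $d(b'-b)\equiv 0$ modulo $I^{j+1}$. Hence
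$b'-b\equiv F+dg$ modulo $I^{j+1}$, where $F$ and $g$ have coefficients in $I^j$.
Then $b'\equiv\phi_F\cdot b+dg$ modulo $I^{j+1}$, and transitivity follows by
induction.

Suppose that $\phi_F\cdot b-b$ is exact, and enlarge $I$ to contain the
coefficients of $F$. If they lie in $I^j$, then projection to $H$ shows that they
lie in $I^{j+1}$. Hence $F=0$.
\end{proof}

\section{Period functions and normalized charts}
We first describe the invariant that we are looking for, and derive its
consequences. We assume that a chart exists.

\begin{definition}\label{def:pf}
A \emph{period function} assigns to each chart $b$ an element
$\kappa(b)\in H\otimes A_+$ and an element $\rho_b\in1+\CO_+$, with the following
properties. We write $\tau_b(f)=\ct(\rho_bf)$.
\begin{enumerate}
\item $\kappa(b)$ and $\rho_b$ are sums of multilinear expressions in $b$. These
are defined over $\Lambda_0/T^E\Lambda_0$ and extended linearly to each $A$.
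\item For $v\in H\otimes\CO$ and $\E\in A$ with $\E^2=0$,
\begin{equation}\label{eq:var}
\kappa(\phi_{\E v}\cdot b)=\kappa(b)+\E\,\tau_b(v).
\end{equation}
\end{enumerate}
\end{definition}

The derivative of a general function $\kappa$ would be an $n\times n$ matrix of
functionals on $\CO$. The content of \eqref{eq:var} is that this matrix is scalar.
This already forces $\rho_b\Omega_0$ to transform as a volume form.

\begin{prop}\label{prop:vol}
For every $\phi\in\CG$ we have $\tau_{\phi\cdot b}\circ\phi=\tau_b$.
\end{prop}
\begin{proof}
Adjoin two new variables $\E,\E'$ of square zero. For $v\in H\otimes\CO$, define
$D_v:\CO\to A$ by $\tau_{\phi_{\E v}\cdot b}=\tau_b+\E D_v$. It is linear in $v$.
Applying \eqref{eq:var} twice,
$$\kappa(\phi_{\E'w}\phi_{\E v}\cdot b)
=\kappa(b)+\E\tau_b(v)+\E'\tau_b(w)+\E\E'D_v(w).$$
For the opposite order the last term is $\E\E'D_w(v)$. By \eqref{eq:group},
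$$\phi_{\E'w}\phi_{\E v}=\phi_{\E\E'u}\,\phi_{\E v}\phi_{\E'w},\qquad
u=\partial_wv-\partial_vw .$$
So one more application of \eqref{eq:var} gives $D_v(w)=D_w(v)+\tau_b(u)$. Put
$R_v=D_v+\tau_b\circ\partial_v$. We have shown that
$$R_v(w)=R_w(v)\quad\text{in } H\otimes A .$$
Take $v=f\xi$ and $w=g\eta$, where $f,g\in\CO$ and $\xi,\eta\in H$ are linearly
independent. This is where $n\geq2$ is used. The equation reads
$R_{f\xi}(g)\,\eta=R_{g\eta}(f)\,\xi$, so both sides vanish. Hence $R_v=0$ for all
$v$ and all charts.

Now write $\phi=\exp\partial_v$ and $\phi^s=\exp(s\partial_v)$. The function
$s\mapsto\tau_{\phi^s\cdot b}(\phi^sf)$ is polynomial. Since
$\phi^{s+\E}=\phi_{\E v}\phi^s$, its derivative is $R_v(\phi^sf)$, computed at the
chart $\phi^s\cdot b$. So it is constant.
\end{proof}

\begin{lemma}\label{lem:shift}
If $\tau_b\circ\phi_F=\tau_b$, then $\kappa(\phi_F\cdot b)=\kappa(b)+\tau_b(F)$.
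\end{lemma}
\begin{proof}
Write $\phi_F=\exp\partial_v$ and $\exp(s\partial_v)=\phi_{F_s}$. The series for
the logarithm shows that $\tau_b\circ\partial_v=0$. By Proposition \ref{prop:vol},
the functional $\tau$ is the same for all the charts $\phi_{F_s}\cdot b$. Hence
$\frac d{ds}\kappa(\phi_{F_s}\cdot b)=\tau_b(v)$. By \eqref{eq:group} we have
$\frac d{ds}F_s=v+\partial_vF_s$, so $\frac d{ds}\tau_b(F_s)=\tau_b(v)$ as well.
\end{proof}

\begin{definition}
A chart $b$ is \emph{normalized} if $\rho_b\in A$ and $\kappa(b)=0$.
\end{definition}

\begin{prop}\label{prop:normal}
Normalized charts exist. If $b$ is normalized, then $\phi_F\cdot b$ is normalized
if and only if $\phi_F$ is normalized.
\end{prop}
\begin{proof}
Let $b$ be any chart, and write $\rho_b=\sum r_\delta y^\delta$. Let $I$ be a
nilpotent ideal containing the coefficients of $\rho_b-1$, and suppose that
$r_\delta\in I^j$ for all $\delta\neq0$. Choose $\xi_\delta\in H$ with
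$\langle\xi_\delta,\delta\rangle=1$, and put
$F=-\sum_{\delta\neq0}r_\delta y^\delta\xi_\delta$. By Proposition \ref{prop:vol},
modulo $I^{j+1}$ we have
$$\tau_{\phi_F\cdot b}(f)=\ct(\rho_b\,\phi_F^{-1}f)
\equiv\ct(\rho_bf)-\ct(\partial_Ff)=r_0\ct f .$$
Repeating this step, as in Moser's argument, we reach a chart with $\rho_b\in A$.
Then $F=-\rho_b^{-1}\kappa(b)$ does not depend on $y$, so $\phi_F$ preserves
$\ct$. By Proposition \ref{prop:vol} and Lemma \ref{lem:shift}, $\phi_F\cdot b$ is
normalized.

Next let $b$ be normalized and $b'=\phi_F\cdot b$. We have
$\tau_{b'}=\rho_b\ct\circ\,\phi_F^{-1}$, and in particular $\tau_{b'}(1)=\rho_b$.
So $\rho_{b'}\in A$ if and only if $\phi_F$ preserves $\ct$. In that case
$\kappa(b')=\rho_b\ct F$ by Lemma \ref{lem:shift}.
\end{proof}

\section{Lagrangian Floer theory}
We list the facts on moduli spaces which are used later. Integration on Kuranishi
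spaces, Stokes' formula and the composition formula for fiber products are those
of \cite[Chapters 7--10]{FOOO2}.

\subsection{Moduli spaces of discs}
Let $L\subset X$ be an oriented spin Lagrangian torus of Maslov class zero, and
let $J$ be a tame almost complex structure. For $\ell\in\{0,1\}$ and $k\geq0$, let
$\CM_{\ell,k}(\beta)$ be the space of stable discs of class
$\beta\in H_2(X,L;\ZZ)$, with $\ell$ interior marked points and $k$ boundary marked
points in counterclockwise order. For $k=0$ the boundary circle may shrink to a
point. These configurations form the space
$$S_\ell(\beta)=\bigsqcup_{\WT\beta\mapsto\beta}\CM^{cl}_{\ell+1}(\WT\beta)\times_XL ,$$
where $\CM^{cl}_{\ell+1}(\WT\beta)$ is the space of stable spheres of class
$\WT\beta\in H_2(X;\ZZ)$.

\begin{theorem}[{\cite[\S\S3, 5]{Fu1}}]\label{thm:fukaya}
The spaces $\CM_{\ell,k}(\beta)$ with $\omega(\beta)<E$ have oriented Kuranishi
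structures with corners, of dimension $n-3+2\ell+k$, and transversal continuous
families of multisections, with the following properties.
\begin{enumerate}
\item They are invariant under cyclic permutation of the boundary marked points.
\item For $\beta\neq0$ they are pulled back from $\CM_{\ell,0}(\beta)$ by the
forgetful map. For $\beta=0$ and $\ell=0$, the space is the product of $L$ with
the moduli space of marked discs, and it is not perturbed.
\item Each boundary evaluation map $ev_j$ is a submersion on the perturbed zero set.
\item The boundary of $\CM_{\ell,k}(\beta)$ consists of the fiber products over $L$
of two such spaces, one for each splitting of the disc at a boundary node, together
with $S_\ell(\beta)$ when $k=0$. The structures and perturbations restrict to those
of the fiber products.
\end{enumerate}
\end{theorem}

We call such data, together with the map $\sa$, a \emph{system of level $E$}. A
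point of a Kuranishi chart is itself a map $(\Sigma,\partial\Sigma)\to(X,L)$, and
coordinate changes preserve this map \cite[\S2]{Fu1}.

Any two systems of level $E$ are joined by a \emph{path}. This consists of a path
$J_t$, a homotopy $\sa_t$, and data as in Theorem \ref{thm:fukaya} on the
parametrized moduli spaces, with $L$ replaced by $L\times[0,1]$. They are obtained
by the induction of \cite[\S\S3, 5]{Fu1} with the parameter $t$ added. This is
written out in \cite[\S11]{Fu1} and \cite{Fu2} for $\ell=0$, and we use the same
construction for $\ell=1$. See also \cite{HH} for a treatment with global charts.

\subsection{Signs}
Let $\theta_j$ be the position of the $j$-th marked point $z_j$ on the boundary
circle. We orient $\CM_{\ell,k}(\beta)$ by the orientation coming from the spin
structure, followed by $d\theta_1\wedge\cdots\wedge d\theta_k$. Thus a marked point
which carries a one-form contributes a counterclockwise line integral, and such
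points can be relabeled without signs. We change all orientations with $\ell=1$ by
a common sign so that $\CM_{1,1}(0)=L$ as oriented spaces.

The $\AI$-structure of $L$ is given on one-forms by
$$\int_La\wedge\fm_\beta(e^b)=\pm\sum_{k\geq0}\int_{\CM_{0,k+1}(\beta)}
ev_1^*a\wedge ev_2^*b\wedge\cdots\wedge ev_{k+1}^*b .$$
The divisor identity \eqref{eq:divisor} follows from property (2). The sign is
independent of $\beta$, and it is the one for which the following rule holds.

\smallskip\noindent
\textbf{Bubbling rule.} \emph{Apply Stokes' formula to the product of a form $\eta$
with copies of $b$ at marked points, and sum over $\beta$ and over the number of
copies. Consider the faces on which a disc bubbles off which has no interior marked
point and carries only copies of $b$. Suppose that on these faces $\eta$ is pulled
back from the other component. Then their total effect is to replace $db$ by
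$\fm(e^b)$ in the terms containing $db$.}
\smallskip

This is the composition formula combined with the boundary orientations of
\cite[Chapter 8]{FOOO}. It is the computation which proves the $\AI$-relations and
the relations for $\fp$ in \cite[Theorem 3.8.9]{FOOO}. It holds for paths too.

\subsection{Transport}
A path gives an $\AI$-structure on $\Omega^*(L\times[0,1])\otimes\CO$ which
satisfies \eqref{eq:divisor}. A bounding cochain $b_0$ at $t=0$ extends to a
bounding cochain $\WT b$ on $L\times[0,1]$. Indeed, at each order the obstruction
is a closed two-form which vanishes on $L\times\{0\}$, so it has a primitive which
vanishes there. The argument of Lemma \ref{lem:torsor} shows that the chart of
$b_0$ determines $\WT b$ up to exact forms. Restriction to $t=1$ therefore defines a
$\CG$-equivariant bijection between the charts of the two systems. We call it
\emph{transport}. It is the map induced by the pseudo-isotopy of \cite{Fu1}, and it
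does not depend on the path (\cite[\S14]{Fu1}, \cite{Tu}, \cite{Y1}).

\subsection{Spheres}
The face $S_1(\beta)$ has dimension $n-2$. Forgetting its free marked point gives a
map to $S_0(\beta)$, which has dimension $n-4$, and the evaluation map $ev$ to $L$
factors through it. We call a Kuranishi structure and perturbation on $S_1(\beta)$
\emph{degenerate} if they are pulled back from $S_0(\beta)$. We use two standard
facts from closed Gromov-Witten theory, which underlie the fundamental class axiom
and the independence of choices (\cite[\S\S17, 23]{FO}, \cite{FOOO2}).
\begin{itemize}
\item[(S1)] Degenerate data exist, and any two are joined by degenerate data over a
given path $J_t$. For such data the integral of a form pulled back from $L$, or from
$L\times[0,1]$, is zero for dimension reasons.
\item[(S2)] Data given over the boundary of an interval or a square of almost
complex structures extend over its interior.
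\end{itemize}

\section{A cochain on the cyclic bar complex}
In this section we construct a period function for each system.

\subsection{Centers}
Fix $\beta$, $k\geq0$ and \emph{weights} $\gamma_1,\dots,\gamma_k\in N$ with
\begin{equation}\label{eq:closing}
\partial\beta+\gamma_1+\cdots+\gamma_k=0 .
\end{equation}
We write $\CP$ for the space $\CM_{1,k}(\beta)$ with these weights attached to the
boundary marked points. Let $u$ be a point of a Kuranishi chart of $\CP$. Going
around its boundary and composing with $\sa$, we obtain a loop in $\TT$. A
\emph{lift} $\WT u$ is a lift of this loop to $V$ which jumps by $\gamma_j$ at $z_j$
and is continuous elsewhere. By \eqref{eq:closing} lifts exist, and they are unique
up to translation by $N$. They form a covering space of each Kuranishi chart,
compatibly with coordinate changes. We write $\WT u(z_j^+)$ for the value just
after $z_j$. It is a local lift of $\sa\circ ev_j$, hence smooth.

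\begin{definition}
A \emph{center} is a strongly smooth $V$-valued function $c$ of the lift, such that
$c(\WT u+\gamma)=c(\WT u)+\gamma$ for $\gamma\in N$.
\end{definition}

A center descends to a map to $\TT$, and an affine combination of centers is a
center. For $k\geq1$ we have the cyclically invariant center
$$c^0(\WT u)=\frac1k\sum_{j=1}^k\WT u(z_j^+).$$
For $k=0$ we choose any center $c^0$. Centers exist locally, because the finite
isotropy groups act trivially on the lifts, $N$ being torsion free. We patch them
by a partition of unity \cite[Chapter 7]{FOOO2}. This may require shrinking the
Kuranishi charts, which changes no integral.

The centers $c^0$ are not compatible with bubbling. We correct this on the outer
collar of \cite[Chapter 17]{FOOO2}. Let $\CP_d$ be the space of triples $(u,D,s)$,
where $D$ is a set of $d$ boundary nodes of $u$ and $s\in[0,1]^D$. It is a bundle of
cubes over the normalized corner of codimension $d$, and $\CP_0=\CP$. Let $\HH\CP$
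be the union of the $\CP_d$, in which a triple with $s_e=0$ is identified with the
triple obtained by removing $e$ from $D$. If $k=0$ we also attach
$S_1(\beta)\times[0,1]$ along $S_1(\beta)\times\{0\}$. The orientation extends to
$\HH\CP$, and we pull back the perturbation.

An integral over $\HH\CP$ means the sum of the integrals over these pieces. Our
forms will be smooth on each piece, with equal restrictions to the faces along which
pieces are glued. Those faces cancel in Stokes' formula. Only the outer faces,
where a collar coordinate is equal to $1$, remain.

For $K\subset D$, cut $u$ at the nodes in $K$, and let $u_K$ be the part which
contains the interior marked point. Each cut node on $u_K$ becomes a marked point.
Its weight is the boundary class of the part cut off there, plus the weights carried
by that part. Then \eqref{eq:closing} holds for $u_K$, and a lift of $u$ restricts
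to a lift $\WT u_K$. We define
\begin{equation}\label{eq:center}
c(\WT u,D,s)=\sum_{K\subset D}\ \prod_{e\in K}s_e\prod_{e\in D\setminus K}(1-s_e)\ c^0(\WT u_K).
\end{equation}
On $S_1(\beta)\times[0,1]$ the boundary loop is constant, and we interpolate
linearly from $c^0$ to the value of its lift. The coefficients in \eqref{eq:center}
add up to one, and the formula respects the identifications at $s_e=0$. So $c$
descends to a piecewise smooth, cyclically invariant map
$$h:\HH\CP\to\TT .$$

\begin{lemma}\label{lem:face}
Let $\CP'\times_L\CM''$ be a face of $\CP$, where $\CP'$ carries the interior marked
point. On the corresponding outer face $\HH{\CP'}\times_L\HH{\CM''}$ of $\HH\CP$,
the center $c$ is pulled back from $\HH{\CP'}$. On $S_1(\beta)\times\{1\}$ we have
$h=\sa\circ ev$.
\end{lemma}
\begin{proof}
Let $e$ be the node, and write $D=D'\sqcup\{e\}\sqcup D''$ according to the two
factors. When $s_e=1$, only the sets $K$ which contain $e$ contribute to
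\eqref{eq:center}. For them $u_K$ does not depend on $K\cap D''$. Summing over
$K\cap D''$ leaves the formula \eqref{eq:center} for $\CP'$. The last assertion is
the definition.
\end{proof}

A form built from $c$ and the evaluation maps is therefore independent of the collar
coordinates of $\CM''$ on this face. Its integral is the integral over
$\HH{\CP'}\times_L\CM''$. Thus the bubbling rule applies on $\HH\CP$ to forms pulled
back by $h$.

\subsection{Definition of the invariant}
For a constant form $\alpha$ on $\TT$, we define $A$-multilinear functions on $C$ by
$$\fp_k^\alpha(a_1y^{\gamma_1},\dots,a_ky^{\gamma_k})=\sum_\beta T^{\omega(\beta)}
\int_{\HH\CP}h^*\alpha\wedge ev_1^*a_1\wedge\cdots\wedge ev_k^*a_k ,\qquad k\geq0 .$$
The sum is over the classes $\beta$ which satisfy \eqref{eq:closing}. Note that the
weight which we gave to a node is the exponent of $y$ in the corresponding term of
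$\fm(e^b)$. The cochain $\fp^\alpha$ on $B^{cyc}C$ is $\fp_0^\alpha$ in length zero
and $\frac1k\fp_k^\alpha$ in length $k\geq1$.

It remains to close up the sphere faces. By (S1) and (S2), we can choose data on
$W(\beta)=S_1(\beta)\times[0,1]$ which are the given ones at $0$ and are degenerate at
$1$. We orient $W(\beta)$ as a further collar of $\CM_{1,0}(\beta)$.

\begin{definition}\label{def:kappa}
For a bounding cochain $b$, we define $\kappa(b)\in H\otimes A_+$ by
$$\int_\TT\alpha\wedge\kappa(b)=\fp^\alpha(e^b)
+\sum_\beta T^{\omega(\beta)}\int_{W(\beta)}(\sa\circ ev)^*\alpha$$
for all constant $(n-1)$-forms $\alpha$. Let $\nu$ be the constant $n$-form of volume
one. For $f\in\CO$ we define
$$\tau_b(f)=\sum_{k\geq1}\fp_k^\nu(f,b,\dots,b),\qquad
\rho_b=\sum_{\gamma\in N}\tau_b(y^\gamma)\,y^{-\gamma}.$$
\end{definition}

The last sum is finite by \eqref{eq:closing}, and $\tau_b(f)=\ct(\rho_bf)$. Modulo
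$A_+$ only $\CM_{1,1}(0)=L$ contributes, so $\rho_b\in1+\CO_+$.

\begin{remark}\label{rem:labels}
By \eqref{eq:closing}, each term of $\kappa(b)$ and of $\rho_b$ is an integral times
the product of $z^\beta$ with the monomials of the inserted terms of $b$. The
integral does not involve $\omega$. In particular, if $b$ and all $z^\beta$ are
supported on $G$, so are $\kappa(b)$ and $\rho_b$.
\end{remark}

\begin{prop}\label{prop:inv}
The element $\kappa(b)$ depends only on the chart of $b$. It is independent of $c^0$
and $W(\beta)$, and it is preserved by transport.
\end{prop}
\begin{proof}
Consider a path and a bounding cochain $\WT b$ on $L\times[0,1]$, with restrictions
$b_0,b_1$. We construct $h$ and $\fp_k^\alpha$ for the parametrized spaces in the same
way, without collars at $t=0,1$. At the two ends we use the restrictions of the
chosen center $c^0$.

The parametrized version of $W(\beta)$ lies over a square. Its data are given on
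three sides, by the path and by the choices of $W(\beta)$ at $t=0,1$. By (S1) we take
degenerate data on the fourth side, and by (S2) we extend over the square. We attach
the result to the parametrized space with $k=0$, and extend $h$ by $\sa_t\circ ev$.

Apply Stokes' formula to
$h^*\alpha\wedge ev_1^*\WT b\wedge\cdots\wedge ev_k^*\WT b$. Sum over $\beta$, the
weights and $k$, with the factor $1/k$ for $k\geq1$. This factor amounts to forgetting
the labels of the marked points, so that every bubbling face is counted once. There
are three kinds of terms.
\begin{enumerate}
\item The ends $t=0,1$ give $\int_\TT\alpha\wedge(\kappa(b_1)-\kappa(b_0))$.
\item The degenerate side gives zero by (S1).
\item By Lemma \ref{lem:face} and the bubbling rule, the terms with $d\WT b$ and the
bubbling faces give
$\pm\sum_{k\geq1}\fp_k^\alpha\big(\fm(e^{\WT b}),\WT b,\dots,\WT b\big)=0$.
\end{enumerate}
The term $\fp_1^\alpha(\fm_0)$ in (3) comes from the boundary of the spaces with
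$k=0$. This is why the words of length zero are needed. We conclude that
$\kappa(b_0)=\kappa(b_1)$.

Now apply this to the product path of one system. Take $\WT b=b+d(tg)$, interpolate
linearly between two choices of $c^0$, and use any two choices of $W(\beta)$. This
proves the first two assertions. The third then follows from the case of a general
path.
\end{proof}

\subsection{The derivative}
\begin{prop}\label{prop:key}
Let $b$ be a bounding cochain, $f\in\CO$, $\xi\in H$, and let $\alpha$ be a constant
$(n-1)$-form. Then
\begin{equation}\label{eq:key}
\sum_{k\geq1}\fp_k^\alpha\big(f(\xi+\partial_\xi b),b,\dots,b\big)
=\sum_{k\geq1}\fp_k^{\alpha\wedge\xi}(f,b,\dots,b).
\end{equation}
\end{prop}
\begin{proof}
We may assume that $f=y^{\gamma_1}$. Write $b=\sum b_\gamma y^\gamma$, so that
$\partial_\xi b=\sum\langle\xi,\gamma\rangle b_\gamma y^\gamma$. The function
$$\chi=\big\langle\xi,\ \WT u(z_1^+)-c\big\rangle$$
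on $\HH\CP$ does not depend on the lift, and $d\chi=ev_1^*\xi-h^*\xi$. We apply
Stokes' formula to
$$\Theta=(-1)^{n-1}\chi\ h^*\alpha\wedge ev_2^*b_{\gamma_2}\wedge\cdots\wedge ev_k^*b_{\gamma_k},$$
multiply by $T^{\omega(\beta)}$, and sum over $k\geq1$, $\beta$ and
$\gamma_2,\dots,\gamma_k$. The terms containing $d\chi$ give
\begin{equation}\label{eq:dchi}
\sum_k\fp_k^\alpha(f\xi,b,\dots,b)-\sum_k\fp_k^{\alpha\wedge\xi}(f,b,\dots,b).
\end{equation}
Since $k\geq1$, there is no sphere face. The bubbling faces are of three types.

First, suppose that $z_1$ is not on the bubble. By Lemma \ref{lem:face},
$\chi\,h^*\alpha$ is pulled back from the other component. So these faces and the
terms containing $db$ add up to terms containing $\fm(e^b)$, which vanish.

Second, suppose that $z_1$ is on the bubble, and that the bubble stays stable when
$z_1$ is forgotten. By Theorem \ref{thm:fukaya} (2), moving $z_1$ gives a non-zero
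tangent vector to the perturbed zero set, on its open dense stratum. Moving $z_1$
changes neither $h$ nor the other evaluation maps. As $\chi$ is a function, the
contraction of $\Theta$ with this vector is zero. So the integral over the face
vanishes.

Third, suppose that the bubble is constant and carries only $z_1$ and one neighbor
$z_j$, of weight $\gamma$. These faces come in pairs, according to whether $z_j$
precedes or follows $z_1$. Both faces of a pair are identified with the same space
$\HH{\CP'}$, on which the node $w$ has weight $\gamma_1+\gamma$. The centers agree by
Lemma \ref{lem:face}. But $\WT u(z_1^+)$ equals $\WT u(w^+)$ if $z_j$ precedes $z_1$,
and $\WT u(w^+)-\gamma$ if it follows. So the pair cancels except for a jump of
$\chi$.

To find the sign, glue the two faces, and use $\varphi=\theta_j-\theta_1$ as the
transverse coordinate. Then $\chi$ drops by $\langle\xi,\gamma\rangle$ as $\varphi$
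increases through $0$. The contribution of the pair is thus obtained by adding
$-\langle\xi,\gamma\rangle\delta(\varphi)d\varphi$ to $d\chi$, where $\delta$ is the
Dirac function. We have
$$-\langle\xi,\gamma\rangle\,\delta(\varphi)d\varphi\wedge ev_j^*b_\gamma
=\langle\xi,\gamma\rangle\,ev_j^*b_\gamma\wedge\delta(\varphi)d\varphi .$$
With the orientations of section 4.2, integration over $z_j$ turns this into
$\langle\xi,\gamma\rangle b_\gamma$ inserted at $w$. Hence the faces of the third
type add $\sum_k\fp_k^\alpha(f\partial_\xi b,b,\dots,b)$ to \eqref{eq:dchi}. The
total is zero, which is \eqref{eq:key}.
\end{proof}

\begin{corollary}\label{cor:pf}
Definition \ref{def:kappa} gives a period function. Transport preserves $\kappa$ and
$\rho$, and so it takes normalized charts to normalized charts.
\end{corollary}
\begin{proof}
For $v=f\xi$ we have $\phi_{\E v}\cdot b=b+\E f(\xi+\partial_\xi b)$. By cyclic
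symmetry, the change of $\fp^\alpha(e^b)$ is $\E$ times the left side of
\eqref{eq:key}. The right side of \eqref{eq:key} is $\tau_b(f)\int_\TT\alpha\wedge\xi$.
This proves \eqref{eq:var} for such $v$, and so for all $v$ by linearity.

With $\E$ a new variable, \eqref{eq:var} expresses $\tau_b$ through $\kappa$ and the
action of $\CG$. Since transport is equivariant, all the assertions of Proposition
\ref{prop:inv} hold for $\tau_b$ as well.
\end{proof}

\begin{remark}
The signs can be checked when there are no discs. Take $b=\E y^\gamma\eta$ with
$\eta\in H$ and $\gamma\neq0$, and take $f=y^{-\gamma}$. The space $\HH\CP$ with two
marked points is $L\times[0,1]$, and up to reparametrization
$h(x,\theta)=\sa(x)+(1-\theta)\gamma$. Write $[\xi]=\int_\TT\alpha\wedge\xi$. Then
$$\fp_1^\alpha(f\partial_\xi b)=\E\langle\xi,\gamma\rangle[\eta],\qquad
\fp_2^\alpha(f\xi,b)=\E\langle\eta,\gamma\rangle[\xi]-\E\langle\xi,\gamma\rangle[\eta],$$
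and $\fp_2^\nu(f,b)=\E\langle\eta,\gamma\rangle$, in agreement with \eqref{eq:key}.
Moreover $\rho_b=1+\E\langle\eta,\gamma\rangle y^\gamma$ is the Jacobian of $\phi_b$,
as Proposition \ref{prop:vol} requires.
\end{remark}

\section{Wall-crossing and periods}
\subsection{Passing to the limit}
Let $G$ be the monoid generated by the pairs $(\omega(\beta),\partial\beta)$ of
stable $J$-holomorphic discs. It is gapped by Gromov compactness. Choose systems of
levels $E_1<E_2<\cdots$ tending to infinity. Truncation followed by transport, with
$J$ constant, maps the charts of each system to those of the preceding one. A
\emph{complete chart} is a compatible sequence of charts supported on $G$. When we
use a path $J_t$, we enlarge $G$ by the classes of all $J_t$-holomorphic discs. By
Lemma \ref{lem:torsor}, two complete charts differ by a unique $\phi_F$, where $F$ is
now a formal series supported on $G\setminus\{0\}$.

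We call $L$ \emph{unobstructed} if charts supported on $G$ exist at every level.
This is the vanishing of the obstruction ideal of \cite{Y1}, called proper
unobstructedness in \cite{Y2}. A complete chart is normalized if it is normalized at
every level.

\begin{lemma}\label{lem:complete}
An unobstructed torus has a normalized complete chart. Any two normalized complete
charts, compared by transport, differ by a $T$-adically convergent product of
elementary maps supported on $G$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:normal} and Remark \ref{rem:labels}, normalized charts
supported on $G$ exist at each level. By Lemma \ref{lem:elem} they form one orbit of
the group generated by the elementary maps supported on $G$. By Corollary
\ref{cor:pf} these orbits form an inverse system. Its maps are surjective, because
elementary maps lift to higher levels. Hence its limit is not empty. For the second
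assertion, apply the proof of Lemma \ref{lem:elem} in increasing order of energy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wall}]
For $J_0$ and $J_1$, all moduli spaces with $\beta\neq0$ are empty. So $b=0$ is a
bounding cochain with $\rho_b=1$ and $\kappa(b)=0$. The wall-crossing map is the
element $\phi_F$ such that transport takes the chart $0$ to $\phi_F\cdot0$. By
Corollary \ref{cor:pf} and Proposition \ref{prop:normal}, it is normalized at every
level. Since $\log f_\gamma=\langle F,\gamma\rangle$, this is the assertion.
\end{proof}

\begin{remark}
For comparison, consider the canonical bundle of $\CC P^2$. The wall-crossing factor
of \cite{CLL} has the form $g(q)+y_1+y_2+q/(y_1y_2)$, where $g(q)$ counts discs with
sphere components, and powers of $T$ have been absorbed in the variables. The
vanishing of the constant term of its logarithm reads
$$\log g=\sum_{k\geq1}(-1)^k\frac{(3k-1)!}{(k!)^3}\,\frac{q^k}{g^{3k}} .$$
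This gives $g=1-2q+5q^2-32q^3+\cdots$, the known open Gromov-Witten invariants.
\end{remark}

\subsection{The mirror}
We recall the construction of \cite{Fu1}, \cite{Tu}, \cite{Y1} in our notation. Action
coordinates identify a neighborhood of $q\in B$ with a neighborhood of $0$ in
$H^1(L_q;\RR)$. A class $\beta$, moved to the fiber over $q+x$, has area
$\omega(\beta)+\langle x,\partial\beta\rangle$. The classical change of coordinates
\begin{equation}\label{eq:classical}
y_q^\gamma=T^{\langle x,\gamma\rangle}\,y_{q+x}^\gamma
\end{equation}
preserves the monomials $z^\beta$.

For small $x$, choose a diffeomorphism $\psi$ of $X$ which is $C^1$-close to the
identity and takes $L_q$ to $L_{q+x}$. Then $\psi_*J$ is tame, and $\psi$ changes the
area of every holomorphic curve by a factor between $1/2$ and $2$. So $\psi$ takes a
system of level $E$ for $(L_q,J)$ to one of level $E/2$ for $(L_{q+x},\psi_*J)$.
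Through \eqref{eq:classical}, it takes complete charts to complete charts. This is
Fukaya's trick. The same bound shows that every series supported on $G$ converges
wherever the valuation of $y$ is such a small $x$.

Cover $B$ by sufficiently small rational polytopes $\Delta_i$ with base points $q_i$,
and choose a complete chart $b_i$ for each $(L_{q_i},J)$. Let $Y_i$ be the affinoid
domain on which the valuation of $y$ lies in $\Delta_i-q_i$. For
$q\in\Delta_i\cap\Delta_j$, move $b_i$ and $b_j$ to $L_q$ by Fukaya's trick, and
compare them by transport along a short path. They differ by a unique map
$\phi_{ij}$. Together with \eqref{eq:classical}, these maps converge on the overlaps
and satisfy the cocycle condition. The mirror $Y$ is obtained by gluing the $Y_i$
with them.

In the cited papers, $b_i$ is the image of $0$ under the $\AI$-homomorphism from the
canonical model. Any other complete chart differs from it by a map supported on $G$,
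which is an automorphism of $Y_i$ over $\Delta_i$. So other choices of $b_i$ give other
atlases of the same space.

\begin{proof}[Proof of Theorem \ref{thm:atlas}]
By Lemma \ref{lem:complete}, we can choose every $b_i$ to be normalized. By Remark
\ref{rem:labels}, Fukaya's trick changes $\kappa$ and $\rho$ only by the substitution
\eqref{eq:classical}. So it preserves normalized charts. By Lemma
\ref{lem:complete} again, each $\phi_{ij}$ is a product of elementary maps, supported
on the monoid of the short path. The area bound holds for this monoid too, so the
product converges over $\Delta_i\cap\Delta_j$.
\end{proof}

\subsection{Periods}
The transition maps of the normalized atlas preserve $\Omega_0$. Hence the forms
$\Omega_0$ on the $Y_i$ glue to a nowhere vanishing form $\Omega$ on $Y$, of residue
one. The isomorphisms between the mirrors for different auxiliary choices are also
given by Fukaya's trick and transport. They preserve normalized charts, so they
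preserve $\Omega$.

We recall the definition of periods from \cite[\S7]{KS}. Over a small polytope, every
invertible function on $Y$ has the form $a\,y^\gamma\exp g$, with
$a\in\Lambda^\times$ and $|g|<1$. Let $\Aff_\Omega$ be the quotient of the sheaf on
$B$ of invertible functions by the subsheaf
$$\{\exp g:\ |g|<1,\ \Res(g\,\Omega)=0\}.$$
It is a local system, and an extension of $\underline N$ by $\Lambda^\times$. The
period map
$$\Per_\Omega:H_1(B;\underline N)\to H_0(B;\Lambda^\times)=\Lambda^\times$$
is the connecting homomorphism of this extension.

Similarly, the sheaf $\Aff$ of affine functions on $B$ with integral slope is an
extension of $\underline N$ by $\RR$. The increment of such a function along a path is
the area swept out by the corresponding loop in the fibers. So the connecting
homomorphism of $\Aff$ is $\sigma\mapsto\omega(\sigma)$.

\begin{proof}[Proof of Theorem \ref{thm:period}]
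Let $l(q_i+x)=\lambda+\langle x,\gamma\rangle$ be a local section of $\Aff$. In the
$i$-th normalized chart, consider the function $y_i^l=T^\lambda y^\gamma$. The change
\eqref{eq:classical} preserves it. So on an overlap we have
$$y_i^l=y_j^l\exp\langle F,\gamma\rangle ,$$
where $\phi_F$ is normalized. Since
$\Res(\langle F,\gamma\rangle\Omega)=\langle\ct F,\gamma\rangle=0$, the two functions
have the same class in $\Aff_\Omega$. We obtain a homomorphism of local systems
$\Aff\to\Aff_\Omega$. It is $\lambda\mapsto T^\lambda$ on the constants, and it
induces the identity of $\underline N$. By naturality of the connecting homomorphism,
$\Per_\Omega(\sigma)=T^{\omega(\sigma)}$.
\end{proof}

\end{document}
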